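\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Lang}{\mathsf{L}}
\newcommand{\hgt}{\mathsf{ht}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sd}{\mathbin{\triangle}}

\title{Deterministic Context-Free Languages on One Counter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A deterministic one-counter automaton is a deterministic pushdown automaton with a single stack symbol besides the bottom marker. We show that it is decidable whether a given deterministic pushdown automaton is equivalent to such an automaton. This settles a problem raised by Valiant in the 1970s. The algorithm rests on a characterization by growth: a deterministic context-free language is a deterministic one-counter language if and only if the words of length at most $n$ fall into $O(n)$ Myhill-Nerode classes.
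\end{abstract}

\section{Introduction}

\paragraph{Containment problems.}
A deterministic pushdown automaton (DPDA) may store much more information than its language requires. The \emph{containment problem} for a class $\mathcal{C}$ of automata asks whether a given DPDA is equivalent to some member of $\mathcal{C}$. Valiant \cite{Val73,Val75} raised this problem for one-counter automata, finite-turn automata and LL$(k)$ languages, and showed that each case is at least as hard as testing regularity.

This paper is about deterministic one-counter automata in the sense of Valiant and Paterson \cite{VP75}. Equivalence of DPDAs is decidable \cite{Sen01}, and this was known much earlier when one of the two is a one-counter automaton \cite{OIH81}. Hence an equivalent one-counter automaton can be found by enumeration if there is one. The difficulty is to recognize that there is none.

\paragraph{Regular languages.}
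The containment problem for finite automata was solved by Stearns \cite{Ste67}, and Valiant \cite{Val75} improved his bounds by one exponential. Later work gave a polynomial time test for deterministic visibly pushdown automata \cite{LS19} and finiteness tests for pushdown processes modulo bisimilarity \cite{Jan20,GP20}. These results decide whether the number of inequivalent configurations is finite. Among classes with infinitely many configurations, containment is known to be decidable for real-time strict DPDAs \cite{OIH80}.

\paragraph{Visibly pushdown languages.}
The result closest to ours is due to B\'ar\'any, L\"oding and Serre \cite{BLS06}, who decide whether a visibly pushdown automaton is equivalent to a visibly counter automaton. In their setting the input dictates the counter value, whereas in Valiant's problem one has to discover what should be counted.

Our approach comes from Ganardi's space trichotomy for visibly pushdown languages over sliding windows \cite{Gan19}. Its key idea is to derive structure from the growth of Myhill-Nerode classes. The classes are represented by configurations. Then either some words can be combined freely into a fooling set of exponential size, or the representatives are confined to a bounded language $w_1^* \cdots w_k^*$. That argument uses a rational function, taken from \cite{BLS06}, which maps each configuration to a canonical equivalent one.

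\paragraph{Deterministic context-free languages.}
We apply this idea to arbitrary DPDAs at the level of linear growth. We prove that a deterministic context-free language is a deterministic one-counter language exactly when its Myhill-Nerode classes grow at most linearly, and that in this case the growth rate has a computable bound. This makes the containment problem for one-counter automata decidable (Theorem~\ref{thm:main}). To the best of our knowledge the problem had remained open. For DPDAs a rational choice of representatives need not exist, and we replace it by linear algebra over a division ring. The proof gives no useful complexity bound, and we do not treat Valiant's other two classes.

Several tools are borrowed from earlier work. Stack contents are viewed as matrices of deterministic series, as in S\'enizergues' proof \cite{Sen01}. Division rings of series were used by Harju and Karhum\"aki for multitape automata \cite{HK91}. Our handling of $\eps$-moves follows the null-transparent stack segments of \cite{Ste67,Val75}. Finally, our characterization has a precursor in group theory: the groups with a one-counter word problem are the virtually cyclic ones \cite{Her91}, that is, those of at most linear growth.

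\section{Preliminaries}

Let $\Sigma$ be a finite alphabet and let $\LL$ be the set of all languages over $\Sigma$. We write $\|K\|$ for the length of a shortest word in $K \in \LL$, where $\|\emptyset\| = \infty$. ``Almost all'' means all but finitely many. A set $J \subseteq \N$ has \emph{positive density} if $\limsup_m |J \cap [0,m]|/m > 0$.

\paragraph{Residuals.}
The \emph{residuals} of $L$ are the languages $u^{-1}L = \{w \mid uw \in L\}$. They correspond to the Myhill-Nerode classes. The \emph{residual growth} of $L$ is
\[
 \rho_L(n) = |\{u^{-1}L \mid u \in \Sigma^{\le n}\}|.
\]
For a finite set $P$ and tuples $x,y \in \LL^P$ let $d(x,y) = \min_{p \in P} \|x_p \sd y_p\|$, where $\sd$ is the symmetric difference. Limits refer to the complete ultrametric $2^{-d}$.

\paragraph{Substitutions.}
A \emph{term} $t$ over $P$ consists of a language $t_0$ and prefix-free languages $t_p$ for $p \in P$, such that $t_0$ and the sets $t_p\Sigma^*$ are pairwise disjoint. We call the $t_p$ with $p \in P$ the \emph{coefficients} of $t$ and put
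\[
 t(x) = t_0 \cup \bigcup_{p \in P} t_p x_p \qquad (x \in \LL^P).
\]
The unions and products in this expression are unambiguous. A \emph{substitution} $f \colon \LL^P \to \LL^{P'}$ is a tuple of terms $(f_q)_{q \in P'}$, with coefficients $f_{q,p}$. Substitutions are closed under composition, and $gf$ means that $f$ is applied first. By unambiguity,
\begin{equation}\label{eq:minplus}
 \|(fx)_q \sd (fy)_q\| = \min_{p \in P} \big( \|f_{q,p}\| + \|x_p \sd y_p\| \big).
\end{equation}
In particular $d(fx,fy) \ge d(x,y)$, so $f$ is continuous. We call $f$ \emph{strict} if no coefficient contains $\eps$. Then $d(fx,fy) \ge d(x,y)+1$. We call $f$ \emph{faithful} if for every $p$ some $f_{q,p}$ is non-empty. Then $f$ is injective.

If $\eps \in f_{q,p}$ then $(fx)_q = x_p$ for all $x$. The \emph{type} of $f$ is the partial function $\theta_f$ which maps $q$ to $p$ in this case. We have $\theta_{gf} = \theta_f \circ \theta_g$.

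The next lemma is a form of the classical periodicity of min-plus matrix powers, cf.\ \cite{DS00}. A proof is in the appendix.

\begin{lemma}\label{lem:affine}
Let $A$ be the $|P|!$-th power of a substitution $\LL^P \to \LL^P$. There is a finite set $\Lambda \subseteq \N$ such that for all $x,y \in \LL^P$ and every substitution $T$ with domain $\LL^P$ one of the following holds:
\begin{itemize}
\item $TA^jx = TA^jy$ for almost all $j$.
\item There are $\lambda \in \Lambda$ and $h \in \Z$ with $d(TA^jx,TA^jy) = \lambda j + h$ for almost all $j$.
\end{itemize}
\end{lemma}

\paragraph{Linear algebra.}
Order the free group over $\Sigma$ by exponent sum, breaking ties by any bi-invariant total order. This order is bi-invariant, and $\Sigma^*$ is well-ordered by it. By the Mal'cev-Neumann theorem \cite{Neu49}, the formal series over this group with well-ordered support and coefficients in the field $\overline{\Q}$ of algebraic numbers form a division ring $\D$. The field $\overline{\Q}$ is central in $\D$, and taking the coefficient at the least element of the support is a homomorphism $\D^\times \to \overline{\Q}^\times$.

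Composing this homomorphism with the Dieudonn\'e determinant \cite{Die43} gives homomorphisms $\det \colon \mathrm{GL}_r(\D) \to \overline{\Q}^\times$. They satisfy $\det(\zeta M) = \zeta^r \det M$ for $\zeta \in \overline{\Q}^\times$, and they commute with automorphisms of $\overline{\Q}$ applied coefficientwise. Since $\det$ is invariant under conjugation, it is defined for every invertible operator on a finite-dimensional space.

All vector spaces are right $\D$-spaces. We identify a language with its characteristic series, and a tuple $x \in \LL^P$ with the column vector $(1,x) \in \D^{1+|P|}$. A substitution is then left multiplication by a matrix of series with integer coefficients. A faithful substitution is injective on tuples of languages, but its matrix may have a kernel.

\paragraph{Finite groups.}
We use the effective form of Zelmanov's solution of the restricted Burnside problem.

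\begin{theorem}[\cite{VZ96,VZ99}]\label{thm:burnside}
There is a computable function $R$ such that every finite group which has at most $k$ generators and satisfies the identity $g^e = 1$, where $e \ge 1$, has order at most $R(k,e)$.
\end{theorem}

\section{Deterministic pushdown automata}

A DPDA has a finite set of states $Q$ and a stack alphabet $\Gamma$ with a bottom marker $\bot$, which is never removed. A \emph{configuration} is a word $\alpha q$ with $\alpha \in \bot(\Gamma \setminus \{\bot\})^*$ and $q \in Q$. Its \emph{height} is $|\alpha|$, and its \emph{head} consists of its last two symbols. Rules have the form $Xp \xrightarrow{a} \beta q$ with $a \in \Sigma \cup \{\eps\}$ and rewrite the head. A head has at most one rule for each $a$, and a head with an $\eps$-rule has no other rule. Runs start in $\bot q_0$, and acceptance is by final states. A \emph{deterministic one-counter automaton} is a DPDA with $|\Gamma \setminus \{\bot\}| = 1$. It may use $\eps$-rules, for instance to reset its counter.

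We assume that the input DPDA of our problem is in the following standard normal form, which can be computed, cf.\ \cite{Val73}. Every head is either \emph{stable} and has a rule for each letter, or it has a popping rule $Xp \xrightarrow{\eps} q$. Some stable heads are accepting, and a word is accepted if the stable configuration reached after reading it has an accepting head. We write $\Lang(\alpha q)$ for the language accepted from $\alpha q$. If the DPDA accepts $L$ and reaches $\alpha q$ on input $u$, then $\Lang(\alpha q) = u^{-1}L$.

The set of reachable configurations is effectively regular \cite{Bue64}. We also need that height and input length are comparable (see the appendix).

\begin{lemma}\label{lem:height}
From a DPDA in normal form one can compute $c \ge 1$ such that every configuration reached on a word of length $n$ has height at most $c(n+1)$, and every reachable configuration of height $m$ is reached on a word of length at most $cm$.
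\end{lemma}

\section{Residual growth and main results}

A deterministic streaming algorithm for $L$ needs exactly $\rho_L(n)$ memory states on inputs of length at most $n$. Our main result therefore says that, within the deterministic context-free languages, $\log_2 n + O(1)$ bits of memory can always be organized as a counter.

\begin{theorem}[One-counter containment]\label{thm:main}
From a DPDA for a language $L$ one can compute a number $C$ such that the following are equivalent:
\begin{enumerate}
\item $L$ is accepted by a deterministic one-counter automaton.
\item $\rho_L(n) \in O(n)$.
\item $\rho_L(n) \le C(n+1)$ for all $n \in \N$.
\end{enumerate}
It is decidable whether these conditions hold. If they do, a deterministic one-counter automaton for $L$ can be computed.
\end{theorem}

\begin{example}
Let $w$ range over $\{a,b\}^*$ and consider
\[
 L_1 = \{ w\#0^{|w|_a+2|w|_b} \}, \qquad
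 L_2 = \{ w\#0^{|w|_a} \} \cup \{ w\#1^{|w|_b} \}.
\]
Both languages have DPDAs which push $w$ and thus reach exponentially many configurations. The residual growth is linear for $L_1$ and quadratic for $L_2$. For $L_2$, two stacks $w,w'$ are equivalent if and only if they are permutations of each other. This relation is not rational, so no rational function selects representatives.
\end{example}

The remainder of this section introduces the two ingredients of the proof.

\paragraph{Pumps.}
A counter value will record how often some stack segment is repeated. Let $A \colon \LL^P \to \LL^P$ be a faithful substitution, let $x \in \LL^P$ with $Ax \ne x$, and let $U$ be the span of $\{A^jx \mid j \in \N\}$. The pair $(A,x)$ is a \emph{pump} if:
\begin{description}
\item[(P1)] $A$ is the $|P|!$-th power of a substitution.
\item[(P2)] There is a strict substitution $\tilde A$ with $\tilde A^j x = A^j x$ for all $j$.
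\item[(P3)] For every $J \subseteq \N$ of positive density, $\{A^jx \mid j \in J\}$ spans $U$.
\end{description}
By (P2) the sequence $A^jx$ has a limit $z$, and $Az = z$. Since $A$ is injective, $A^jx \ne z$ for all $j$. By (P3), $A$ maps $U$ bijectively onto itself.

A substitution $T$ with domain $\LL^P$ is \emph{moving} if $TA^jx \ne Tz$ for almost all $j$. Otherwise the sequence $TA^jx$ is eventually constant, by Lemma~\ref{lem:affine}. We write $T \sim T'$ if $TA^i$ and $T'A^{i'}$ agree on $U$ for some $i,i' \in \N$. This is an equivalence relation, which says that the sequences $TA^jx$ and $T'A^jx$ coincide up to a shift. Since $AU = U$, we can always take $i = 0$ or $i' = 0$.

\begin{proposition}\label{prop:finite}
Let $(A,x)$ be a pump and let $B_0 \subseteq B_1 \subseteq \cdots \subseteq \LL^{P'}$ with $|B_m| \in O(m)$. Let $\mathcal{T}$ be a set of moving substitutions such that each $T \in \mathcal{T}$ has a constant $c_T$ with $TA^jx \in B_{j+c_T}$ for all $j$. Then $\mathcal{T}/{\sim}$ is finite.
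\end{proposition}

\begin{proof}
By Lemma~\ref{lem:affine}, each function $j \mapsto d(TA^jx,Tz)$ is eventually affine, with a slope from a fixed finite set. The slope is positive because $TA^jx$ converges to $Tz$. It suffices to bound the number $K$ of pairwise inequivalent $T_1,\dots,T_K \in \mathcal{T}$ with the same slope $\lambda$. Choose $j_0$ such that $d(T_iA^jx,T_iz) = \lambda j + h_i$ for all $i$ and all $j \ge j_0$. From $j_0$ on, each sequence $T_iA^jx$ is injective.

Fix $i \ne i'$ and consider the pairs $j,j' \ge j_0$ with $T_iA^jx = T_{i'}A^{j'}x$. If there are infinitely many, then the limits $T_iz$ and $T_{i'}z$ are equal. Hence $\lambda j + h_i = \lambda j' + h_{i'}$, so $b = j'-j$ is the same for all pairs, say $b \ge 0$. The set of these $j$ does not have positive density, since otherwise $T_i$ and $T_{i'}A^b$ would agree on $U$ by (P3).

Therefore the set $\{T_iA^jx \mid 1 \le i \le K,\ j_0 \le j \le m\}$ has $Km - o(m)$ elements. It is contained in $B_{m+O(1)}$, and so $K \le \limsup_m |B_m|/m$.
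\end{proof}

\paragraph{Substitution systems.}
A \emph{substitution system} $\G$ is a finite directed multigraph with a root. Each vertex $v$ has a finite index set $P_v$, which is empty for the root. Each edge from $v$ to $v'$ carries a faithful substitution $\LL^{P_v} \to \LL^{P_{v'}}$. We use the same name for a path and for the composition of its substitutions. A \emph{loop} is a closed path.

A \emph{node} is a pair $(v,x)$ such that some path from the root to $v$ maps the empty tuple to $x$. We call $x$ its \emph{value}, and the least length of such a path its \emph{depth}. The \emph{growth} $\gamma_\G(m)$ is the number of nodes of depth at most $m$.

The system has \emph{size at most $k$} if $k$ bounds the number of vertices, the number of edges, all $|P_v|$, and $\|K\|$ for every non-empty coefficient $K$ of an edge. In this case \eqref{eq:minplus} and faithfulness give, for every path $\delta$,
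\begin{equation}\label{eq:lipschitz}
 d(x,y) \le d(\delta x,\delta y) \le d(x,y) + k|\delta|.
\end{equation}
Our main technical result, proved in Section~\ref{sec:linear}, describes the systems of linear growth. Its second part plays the role of the bounded language of representatives in \cite{Gan19}.

\begin{theorem}\label{thm:systems}
There is a computable function $F$ such that every substitution system $\G$ of size at most $k$ with $\gamma_\G(m) \in O(m)$ has the following properties.
\begin{enumerate}
\item[(a)] $\gamma_\G(m) \le F(k)(m+1)$ for all $m$.
\item[(b)] Almost all nodes lie on finitely many \emph{rays}. A ray is a sequence $(v',\delta A^jx)_{j \in \N}$, where $(v,x)$ is a node, $A$ is a loop at $v$, $(A,x)$ is a pump, and $\delta$ is a path from $v$ to $v'$.
\end{enumerate}
\end{theorem}

\section{Reduction to substitution systems}

Fix a DPDA in normal form for $L$, and let $c$ be the constant from Lemma~\ref{lem:height}.

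\paragraph{The system of a DPDA.}
For a head $Xq$ consider the runs which start in $Xq$ with nothing below $X$. Let $t^{Xq}_p$ be the set of inputs of runs which end in state $p$ with empty stack. Let $t^{Xq}_0$ be the set of inputs of runs which end with an accepting stable head. By determinism these languages form a term $t^{Xq}$, and
\begin{equation}\label{eq:stack}
 \Lang(\alpha Xq) = t^{Xq}_0 \cup \bigcup_{p :\, t^{Xq}_p \ne \emptyset} t^{Xq}_p \, \Lang(\alpha p).
\end{equation}

To obtain faithful substitutions we keep, at each stack level, only the states in which that level can be exposed. Take a deterministic finite automaton for the reachable configurations, with initial state $s_0$. The vertices of $\G$ are the pairs $(s,P)$ of a state of this automaton and an index set $P \subseteq Q$. The root is $(s_0,\emptyset)$. For every transition $s \xrightarrow{X} s'$ with $X \in \Gamma$ and every $P' \subseteq Q$ there is an edge labelled $X$ from $(s,P)$ to $(s',P')$, where
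\[
 P = \{ p \in Q \mid t^{Xq}_p \ne \emptyset \text{ for some } q \in P' \}.
\]
It carries the faithful substitution $(t^{Xq})_{q \in P'}$. A vertex $(s,\{q\})$ is \emph{final} if the finite automaton accepts the word $q$ from $s$. We regard values at final vertices as languages. We delete all vertices which are not on a path from the root to a final vertex. The coefficients are effectively context-free, so a bound $k$ on the size of $\G$ is computable.

\begin{lemma}\label{lem:system}
The values at final vertices are exactly the residuals of $L$. The residual $u^{-1}L$ occurs there at depth at most $c(|u|+1)$, and a value occurring there at depth $m$ equals $u^{-1}L$ for some $u$ with $|u| \le cm$. Moreover,
\[
 \rho_L(n) \le \gamma_\G(c(n+1)) \qquad\text{and}\qquad \gamma_\G(m) \le k \, \rho_L(c(m+k)).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:stack} and induction, a path labelled $\alpha$ from the root to $(s,P)$ yields the value $(\Lang(\alpha p))_{p \in P}$. If it ends in a final vertex $(s,\{q\})$, then $\alpha q$ is reachable. Conversely, every reachable configuration $\alpha q$ arises in this way: the index sets are determined from the top of the stack downwards, and the lowest one is empty because $\bot$ is never removed. Together with Lemma~\ref{lem:height} this proves everything except the last inequality. For that, fix for every vertex a path of length at most $k$ to a final vertex, and recall that this path acts injectively.
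\end{proof}

\paragraph{Construction of the counter.}
Rays provide the states and counter values of a one-counter automaton. It remains to make them compatible with reading a letter.

\begin{proposition}\label{prop:counter}
If $\rho_L(n) \in O(n)$ then $L$ is accepted by a deterministic one-counter automaton.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:system} the system $\G$ has linear growth. By Theorem~\ref{thm:systems}(b), almost all residuals occur in finitely many sequences of residuals $r(j) = \delta A^jx$, where $(A,x)$ is a pump.

Fix such a sequence $r$ and a word $w$. All words in the coefficients of the term $\delta \tilde A^{|w|}$ have length at least $|w|$. Applying $w^{-1}$ to each language of this term therefore gives a term $T_w$ with
\[
 w^{-1}r(j+|w|) = T_wA^jx \qquad \text{for all } j \in \N.
\]
Let $\ell$ be the length of the loop $A$ and put $B_m = \{u^{-1}L \mid |u| \le c\ell m\}$. By Lemma~\ref{lem:system} we have $T_wA^jx \in B_{j+c_w}$ for a constant $c_w$. So Proposition~\ref{prop:finite} applies to the moving terms $T_w$. It shows that the sequences $j \mapsto w^{-1}r(j)$ which are not eventually constant fall into finitely many classes, up to a shift and finitely many entries.

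Let $\mathcal{S}$ consist of the sequences $r$, one sequence $w^{-1}r$ from each of these classes, and a constant sequence for each of the finitely many residuals not yet covered. Then $\mathcal{S}$ is finite, and the languages $s(j)$ with $s \in \mathcal{S}$ and $j \in \N$ are exactly the residuals of $L$. There is a threshold $j_0$ such that for all $s \in \mathcal{S}$ and $a \in \Sigma$ one of the following holds:
\begin{itemize}
\item There are $s' \in \mathcal{S}$ and an integer $b \ge -j_0$ with $a^{-1}s(j) = s'(j+b)$ for all $j \ge j_0$.
\item There are $s' \in \mathcal{S}$ and $b \in \N$ with $a^{-1}s(j) = s'(b)$ for all $j \ge j_0$.
\end{itemize}
Every $s \in \mathcal{S}$ converges, so we may also assume that the truth of $\eps \in s(j)$ is the same for all $j \ge j_0$.

The one-counter automaton maintains a pair $(s,j)$ such that $s(j)$ is the residual of the input read so far. It keeps $s$ and $\min(j,j_0)$ in its state and $\max(j-j_0,0)$ on the counter. For $j \ge j_0$, a letter either adds a constant to $j$ or resets $j$ to a constant. Both can be done by $\eps$-moves through non-final states. The initial pair and the finitely many updates for $j < j_0$ are built into the rules. After an update the state is final if and only if $\eps \in s(j)$.
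\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A terminating sequence of $\eps$-moves raises the stack of a DPDA by a bounded amount. Hence, directly after its first $n$ letters, a one-counter automaton has counter value $O(n)$. Thus (1) implies (2). Proposition~\ref{prop:counter} is the converse. By Lemma~\ref{lem:system} and Theorem~\ref{thm:systems}(a), (2) implies (3) with $C = 2cF(k)$. Clearly (3) implies (2).

The algorithm runs two searches in parallel. The first enumerates all deterministic one-counter automata and tests each for equivalence with the given DPDA, which is decidable \cite{OIH81,Sen01}. The second looks for a number $n$, more than $C(n+1)$ words of length at most $n$, and for any two of these words $u,u'$ a word $w$ such that exactly one of $uw,u'w$ lies in $L$. The first search succeeds if and only if (1) holds, and the second if and only if (3) fails.
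\end{proof}

\section{Systems of linear growth}\label{sec:linear}

We now prove Theorem~\ref{thm:systems}. Let $\G$ be a system of size at most $k$ with $\gamma_\G(m) \in O(m)$. We first show that every long shortest path meets a pump after a computable number of steps. By Proposition~\ref{prop:finite}, the paths leaving this pump fall into finitely many classes. We then bound the number of classes in terms of $k$ alone, independently of the unknown constant in $O(m)$.

\paragraph{Periodic subspaces.}
Both steps need a bound on periods. It is a noncommutative version of the familiar bound on roots of unity among the quotients of eigenvalues of a rational matrix, cf.\ \cite{BM76}.

\begin{lemma}\label{lem:period}
Let $M$ be a square matrix over $\D$ of dimension at most $n$ whose entries have rational coefficients, and let $N = (2n^6)!$. If a subspace $W$ satisfies $M^tW = W$ for some $t \ge 1$, then $M^NW = W$.
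\end{lemma}

\begin{proof}
We may assume that $N$ divides $t$. By a module we mean a vector space with a linear operator. Consider those composition factors of the whole space on which $M$ is invertible, and let $E \subseteq \overline{\Q}^\times$ be the set of determinants of $M$ on these factors. Then $|E| \le n$. Every automorphism of $\overline{\Q}$ fixes $M$ and so maps composition series to composition series. By the Jordan-H\"older theorem it preserves $E$. Hence the elements of $E$ have degree at most $n$ over $\Q$.

The space $V = \sum_{i=0}^{t-1} M^iW$ satisfies $MV = V$. For a $t$-th root of unity $\zeta$, let $V_\zeta$ be $V$ with the operator $\zeta M$. It has the same invariant subspaces as $V_1$. Suppose that $V_\zeta$ and $V_\xi$ have a common composition factor, of dimension $r \le n$. Comparing determinants gives $\zeta^r e = \xi^r e'$ for some $e,e' \in E$. So $\zeta/\xi$ has degree at most $n^3$. Its order $m$ satisfies $m \le 2\varphi(m)^2 \le 2n^6$, where $\varphi$ is Euler's function. Hence $\zeta^N = \xi^N$.

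Equip the space of sequences $(V/W)^\N$ with the shift operator. The maps
\[
 \psi_\zeta \colon V_\zeta \to (V/W)^\N, \qquad \psi_\zeta(y) = (\zeta^jM^jy + W)_{j \in \N}
\]
are module homomorphisms. Let $y \in W$. The sum of $\psi_\zeta(y)$ over all $t$-th roots of unity is zero: if $t$ divides $j$ then $M^jy \in W$, and otherwise $\sum_\zeta \zeta^j = 0$. Thus
\[
 \sum_{\zeta^N = 1} \psi_\zeta(y) = - \sum_{\zeta^N \ne 1} \psi_\zeta(y).
\]
This element lies in both $\sum_{\zeta^N=1} \psi_\zeta(V_\zeta)$ and $\sum_{\zeta^N \ne 1} \psi_\zeta(V_\zeta)$. These finite-dimensional modules have no common composition factor, so the element is zero. Its entry at position $j = N$ is $N \cdot M^Ny + W$. Hence $M^NW \subseteq W$, and equality holds because $M$ is injective on $V$.
\end{proof}

From now on $N$ is the number from Lemma~\ref{lem:period} for $n = 2k+2$. It is a multiple of $k!$.

\paragraph{Finding a pump.}
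Loops of the same idempotent type act as contractions. As in \cite{Gan19}, slow growth excludes a fooling set built from two loops. Here this forces the contractions to share their fixed point.

\begin{proposition}\label{prop:pump}
There is a number $H$, computable from $k$, with the following property. Every shortest path to a node of depth greater than $H$ passes, within its first $H$ edges, through a node $(v,x)$ such that $(f^N,x)$ is a pump for some loop $f$ at $v$ of length at most $H$.
\end{proposition}

\begin{proof}
By Ramsey's theorem we can compute $H$ such that every path of length $H$ has $k+2$ positions at the same vertex $v$ for which all loops between two of these positions have the same type $\theta$. In particular $\theta \circ \theta = \theta$. Let $x_0,\dots,x_{k+1}$ be the values at these positions and let $f_1,\dots,f_{k+1}$ be the consecutive loops, so that $x_i = f_ix_{i-1}$. On a shortest path the values $x_i$ are distinct.

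Let $Y$ be the set of tuples in $\LL^{P_v}$ which agree with $x_1$ on the domain of $\theta$. If $p$ is in this domain then so is $\theta(p)$, and
\[
 (x_1)_{\theta(p)} = (x_0)_{\theta(\theta(p))} = (x_0)_{\theta(p)} = (x_1)_p.
\]
Hence each $f_i$ maps $Y$ into itself. On $Y$ it agrees with the strict substitution obtained by replacing its $p$-th term by the constant $(x_1)_p$, for all $p$ in the domain of $\theta$. So $f_i$ is a contraction of the complete space $Y$ and has a unique fixed point there.

Suppose that $f_i$ and $f_{i'}$ have different fixed points. Then $f_i^\ell Y$ and $f_{i'}^\ell Y$ are disjoint for large $\ell$. Since both maps are injective, the $2^m$ products of $m$ factors from $\{f_i^\ell,f_{i'}^\ell\}$ send $x_1$ to distinct values of depth $O(m)$. This contradicts linear growth. Thus all $f_i$ have the same fixed point $z$, and $x_1 \ne z$ because $x_2 \ne x_1$.

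Let $S_m$ be the set of images of $x_1$ under products of at least $m$ factors from $\{f_1,\dots,f_{k+1}\}$. By contraction and injectivity,
\begin{equation}\label{eq:escape} m \le d(y,z) < \infty \qquad \text{for all } y \in S_m.
\end{equation}
The spans $V_m$ of the sets $S_m$ are non-zero, have dimension at most $k+1$, and satisfy $V_{m+1} = \sum_i f_iV_m \subseteq V_m$. Once two consecutive spans are equal, the chain is constant. Hence $V_m = V_k$ for all $m \ge k$.

Put $f = f_1$. We claim that $f$ is bijective on $V_k$. Since $f$ is injective on tuples, the sequences $(f^jy)_{j \in \N}$ with $y \in S_k \setminus fS_k$ have no repetitions and are pairwise disjoint. Any $K$ of them contribute at least $Km$ nodes of depth at most $|f|m + O(1)$. By linear growth, $S_k \setminus fS_k$ is therefore finite. By \eqref{eq:escape} we get $S_m \subseteq fS_k$ for large $m$, and so $V_k = V_m \subseteq fV_k$. This proves the claim.

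Now put $x = x_{k+1} \in S_k$ and $A = f^N$. We have $Ax \ne x$ since $x \ne z$, and (P1) and (P2) hold. The span $U$ of the tuples $A^jx$ lies in $V_k$, so $A$ is injective on $U$.

For (P3) we use a density argument known from work on the dynamical Mordell-Lang problem \cite{BGT15}. Let $J$ have positive density. Among its subsets of positive density choose $J'$ such that the span $W$ of $\{A^jx \mid j \in J'\}$ has least dimension. For some $t \ge 1$ the set $J'' = \{j \in J' \mid j+t \in J'\}$ has positive density, since otherwise arbitrarily many translates of $J'$ would be disjoint up to sets of density zero. By minimality, the tuples $A^jx$ with $j \in J''$ span $W$. Hence $A^tW \subseteq W$, and so $f^{Nt}W = W$. Lemma~\ref{lem:period} gives $AW = W$. As $W$ contains some $A^jx$ and $A$ is injective on $U$, it contains $x$. Thus $W = U$.
\end{proof}

\paragraph{Classes of paths.}
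Fix a node $(v,x)$ and a pump $(A,x)$ with $A = f^N$ as in Proposition~\ref{prop:pump}, with span $U$ and limit $z$. Two paths starting at $v$ are in the same \emph{class} if they end at the same vertex and are $\sim$-equivalent. Every path is injective, hence moving. By Proposition~\ref{prop:finite} there are only finitely many classes: for paths ending at $v'$, take for $B_m$ the values at $v'$ of depth at most $NHm$.

By Lemma~\ref{lem:affine} and \eqref{eq:lipschitz} there is an integer $\lambda$ with $1 \le \lambda \le kNH$ such that every path $\delta$ starting at $v$ has a \emph{height} $\hgt(\delta) \in \Z$ with
\[
 d(\delta A^jx,\delta z) = \lambda j + \hgt(\delta) \qquad \text{for almost all } j.
\]
By \eqref{eq:lipschitz}, appending an edge increases the height by a number between $0$ and $k$. If $\delta$ and $\delta'A^b$ agree on $U$, then $\delta z = \delta' z$ by continuity, and so $\hgt(\delta) = \hgt(\delta') + \lambda b$. Consequently, for $\delta,\delta'$ in the same class,
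\begin{equation}\label{eq:class}
 \hgt(\delta) \ge \hgt(\delta') \quad\Longrightarrow\quad
 \delta = \delta'A^b \text{ on } U, \text{ where } b = \frac{\hgt(\delta)-\hgt(\delta')}{\lambda} \in \N.
\end{equation}

Appending an edge $g$ from $v'$ to $v''$ maps classes ending at $v'$ to classes ending at $v''$. This map is injective. Indeed, if $g\delta A^{i+j}x = g\delta'A^{i'+j}x$ for all $j$, then we can cancel $g$, because its arguments are tuples of languages. Hence the loops at $v'$ permute the finitely many classes ending at $v'$. These permutations form a finite group $\Pi_{v'}$.

\begin{lemma}\label{lem:exponent}
The group $\Pi_{v'}$ has at most $k$ generators, and its exponent divides $\lambda N^2$.
\end{lemma}

\begin{proof}
Every edge in the strongly connected component of $v'$ lies on a cycle and so induces a bijection between sets of classes. For each vertex $u$ of the component fix a path $\pi_u$ from $v'$ to $u$ and a path $\tau_u$ back. An edge $g$ from $u$ to $u'$ gives the permutation
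\[
 \pi_{u'}^{-1}g\pi_u = (\tau_{u'}\pi_{u'})^{-1}(\tau_{u'}g\pi_u) \in \Pi_{v'}.
\]
If we take $\pi_{v'}$ to be empty, every loop acts as a product of these at most $k$ permutations.

Now let $g$ be a loop at $v'$ and let $\delta$ be a path from $v$ to $v'$. For some $t \ge 1$ the paths $g^t\delta$ and $\delta$ are in the same class. By \eqref{eq:class} we have $g^t\delta = \delta A^b$ on $U$ for some $b \in \N$. Hence
\begin{equation}\label{eq:iterate}
 g^{ti}\delta = \delta A^{bi} \text{ on } U \qquad \text{for all } i \in \N,
\end{equation}
and $g^t\delta z = \delta z$ by continuity. It follows that
\[
 d(g^{tNi}\delta x,\, g^{tNi}\delta z) = d(\delta A^{bNi}x,\, \delta z) = \lambda bNi + O(1).
\]
On the other hand, Lemma~\ref{lem:affine} applied to $g^N$ gives $\mu \in \N$ with $d(g^{Ni}\delta x, g^{Ni}\delta z) = \mu i + O(1)$. Comparing slopes yields $\mu t = \lambda bN$.

Taking $i = \lambda N$ in \eqref{eq:iterate} now gives $(g^{\lambda N})^t\delta = \delta(A^\mu)^t$ on $U$. Let $M$ be the block diagonal matrix with blocks $A^\mu$ and $g^{\lambda N}$, which has dimension at most $2k+2$. Since $AU = U$, the subspace
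\[
 W = \{(y,\delta y) \mid y \in U\}
\]
satisfies $M^tW = W$. Lemma~\ref{lem:period} gives $M^NW = W$, which means $g^{\lambda N^2}\delta = \delta A^{\mu N}$ on $U$. Thus $g^{\lambda N^2}$ fixes the class of $\delta$.
\end{proof}

\begin{proposition}\label{prop:bound}
The number of classes is at most a number $K$ computable from $k$.
\end{proposition}

\begin{proof}
Put $r = R(k,(kNH)!\,N^2)$. By Lemma~\ref{lem:exponent} and Theorem~\ref{thm:burnside}, every group $\Pi_{v'}$ has order at most $r$. Let $\delta$ be a shortest path in its class. Its initial segments lie in distinct classes, since otherwise $\delta$ could be shortened. The classes of the initial segments which end at a given vertex $v'$ lie in one orbit of $\Pi_{v'}$. Hence $|\delta| < kr$, and we can take $K = (k+1)^{kr}$.
\end{proof}

We can now finish the proof of Theorem~\ref{thm:systems}. There are at most $(k+1)^H$ nodes of depth at most $H$. By Proposition~\ref{prop:pump}, every other node of depth at most $m$ has the form $(v',\delta x)$, where $|\delta| \le m$ and $(v,x)$ comes with one of at most $(k+1)^{2H}$ pumps $(A,x)$.

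Fix one of these pumps. The paths $\delta$ with $|\delta| \le m$ have at most $km+1$ different heights. By \eqref{eq:class}, the class and the height of $\delta$ determine the node $(v',\delta x)$. Therefore
\[
 \gamma_\G(m) \le (k+1)^H + (k+1)^{2H}K(km+1),
\]
which proves (a). Heights are bounded from below, so each class contains a path $\delta'$ of least height. By \eqref{eq:class}, every path $\delta$ in this class satisfies $\delta x = \delta'A^bx$ for some $b \in \N$. Hence one ray for each pump and each class covers all nodes of depth greater than $H$. This proves (b). \qed

\begin{thebibliography}{99}

\bibitem{BLS06} V.~B\'ar\'any, C.~L\"oding, and O.~Serre. Regularity problems for visibly pushdown languages. In \emph{Proc.\ STACS}, 2006.

\bibitem{BGT15} J.~P. Bell, D.~Ghioca, and T.~J. Tucker. The dynamical Mordell-Lang problem for Noetherian spaces. \emph{Funct.\ Approx.\ Comment.\ Math.}, 53, 2015.

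\bibitem{BM76} J.~Berstel and M.~Mignotte. Deux propri\'et\'es d\'ecidables des suites r\'ecurrentes lin\'eaires. \emph{Bull.\ Soc.\ Math.\ France}, 104, 1976.

\bibitem{Bue64} J.~R. B\"uchi. Regular canonical systems. \emph{Arch.\ Math.\ Logik Grundlagenforsch.}, 6, 1964.

\bibitem{DS00} B.~De Schutter. On the ultimate behavior of the sequence of consecutive powers of a matrix in the max-plus algebra. \emph{Linear Algebra Appl.}, 307, 2000.

\bibitem{Die43} J.~Dieudonn\'e. Les d\'eterminants sur un corps non commutatif. \emph{Bull.\ Soc.\ Math.\ France}, 71, 1943.

\bibitem{Gan19} M.~Ganardi. Visibly pushdown languages over sliding windows. In \emph{Proc.\ STACS}, 2019.

\bibitem{GP20} S.~G\"oller and P.~Parys. Bisimulation finiteness of pushdown systems is elementary. In \emph{Proc.\ LICS}, 2020.

\bibitem{HK91} T.~Harju and J.~Karhum\"aki. The equivalence problem of multitape finite automata. \emph{Theoret.\ Comput.\ Sci.}, 78, 1991.

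\bibitem{Her91} T.~Herbst. On a subclass of context-free groups. \emph{RAIRO Inform.\ Th\'eor.\ Appl.}, 25, 1991.

\bibitem{Jan20} P.~Jan\v{c}ar. Deciding semantic finiteness of pushdown processes and first-order grammars w.r.t.\ bisimulation equivalence. \emph{J.\ Comput.\ System Sci.}, 109, 2020.

\bibitem{LS19} C.~L\"oding and C.~Spinrath. Decision problems for subclasses of rational relations over finite and infinite words. \emph{Discrete Math.\ Theor.\ Comput.\ Sci.}, 21(3), 2019.

\bibitem{Neu49} B.~H. Neumann. On ordered division rings. \emph{Trans.\ Amer.\ Math.\ Soc.}, 66, 1949.

\bibitem{OIH80} M.~Oyamaguchi, Y.~Inagaki, and N.~Honda. A real-time strictness test for deterministic pushdown automata. \emph{Inform.\ and Control}, 47, 1980.

\bibitem{OIH81} M.~Oyamaguchi, Y.~Inagaki, and N.~Honda. The equivalence problem for two dpda's, one of which is a finite-turn or one-counter machine. \emph{J.\ Comput.\ System Sci.}, 23, 1981.

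\bibitem{Sen01} G.~S\'enizergues. $L(A)=L(B)$? Decidability results from complete formal systems. \emph{Theoret.\ Comput.\ Sci.}, 251, 2001.

\bibitem{Ste67} R.~E. Stearns. A regularity test for pushdown machines. \emph{Inform.\ and Control}, 11, 1967.

\bibitem{Val73} L.~G. Valiant. \emph{Decision Procedures for Families of Deterministic Pushdown Automata}. PhD thesis, University of Warwick, 1973.

\bibitem{Val75} L.~G. Valiant. Regularity and related problems for deterministic pushdown automata. \emph{J.\ ACM}, 22(1), 1975.

\bibitem{VP75} L.~G. Valiant and M.~S. Paterson. Deterministic one-counter automata. \emph{J.\ Comput.\ System Sci.}, 10, 1975.

\bibitem{VZ96} M.~Vaughan-Lee and E.~I. Zelmanov. Upper bounds in the restricted Burnside problem II. \emph{Internat.\ J.\ Algebra Comput.}, 6, 1996.

\bibitem{VZ99} M.~Vaughan-Lee and E.~I. Zelmanov. Bounds in the restricted Burnside problem. \emph{J.\ Austral.\ Math.\ Soc.\ Ser.\ A}, 67, 1999.

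\end{thebibliography}

\appendix

\section{Proof of Lemma~\ref{lem:affine}}

Let $A = g^\sigma$ with $\sigma = |P|!$. Consider the graph on $P$ with an edge of weight $\|g_{q,p}\|$ from $q$ to $p$ whenever $g_{q,p} \ne \emptyset$. The \emph{cost} of a walk from $q$ to $p$ is the sum of its edge weights, of $\min_r \|T_{r,q}\|$, and of $\|x_p \sd y_p\|$. By \eqref{eq:minplus}, the number $d_j = d(TA^jx,TA^jy)$ is the least cost of a walk with $\sigma j$ edges. Call a walk \emph{admissible} if its cost is finite and its length is divisible by $\sigma$.

If no admissible walk meets a cycle, then $d_j = \infty$ for almost all $j$. Otherwise let $\mu$ be the least mean edge weight of a simple cycle which meets an admissible walk. The length of a simple cycle divides $\sigma$. Hence $\sigma\mu \in \N$, and this number lies in a finite set which depends only on $g$. Inserting copies of the cycle into the walk shows $d_j \le \sigma\mu j + O(1)$ for large $j$.

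Every walk decomposes into simple cycles and one simple path. This gives $d_j \ge \sigma\mu j - O(1)$. It also shows that for large $j$ a cheapest walk must meet a simple cycle of mean weight $\mu$, since otherwise its cost would exceed the upper bound. Inserting copies of that cycle with $\sigma$ edges in total gives $d_{j+1} \le d_j + \sigma\mu$. So the integers $d_j - \sigma\mu j$ are bounded from below and eventually non-increasing. Hence they are eventually constant. \qed

\section{Proof of Lemma~\ref{lem:height}}

Let $\ell \ge 1$ bound $|\beta|$ for all rules $Xp \xrightarrow{a} \beta q$. Since $\eps$-rules only pop, the height after $n$ letters is at most $\ell(n+1)$.

Now consider a run from $\bot q_0$ to a configuration of height $m$. Cut it at every configuration after which all heights are strictly larger. The heights at the cuts increase strictly, so there are at most $m$ pieces. The first piece ends at height $1$. Each later piece begins with a push, and it ends at the last configuration of least height among all configurations after that push. Therefore every piece rewrites its initial head $Xp$ into some $\beta q$ with $|\beta| \le \ell$, without touching the stack below.

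There are finitely many pairs $(Xp,\beta q)$ of this form. For each of them, the inputs of runs from $Xp$ to $\beta q$ form an effectively context-free language, so we can compute a shortest input if there is one. Let $c \ge \ell$ bound the lengths of these inputs. Replacing every piece by a run on a shortest input yields a word of length at most $cm$ which reaches the same configuration. \qed

\end{document}
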